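# Approximating Maximum Planar Subgraph beyond one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 0.532-approximation for Maximum Planar Subgraph. The best previous ratio was 4/9 + 1/747 < 0.446. We also obtain ratio 1/2 − ε for arbitrary nonnegative edge weights, and improved ratios for two related problems. The proofs use structures resembling the "tents" of Kociumaka and Pilipczuk's Feedback Vertex Set algorithm.

## 1. Introduction

Maximum Planar Subgraph asks for a planar subgraph with as many edges as possible in a simple graph G = (V,E). We write n = |V|.

**Previous results.** A spanning tree gives ratio 1/3. Călinescu, Fernandes, Finkler and Karloff [1] obtained 4/9 using graphic matroid parity, and proved APX-hardness. That ratio stood for more than 25 years, until Călinescu and Uniyal [5] improved it to 4/9 + 1/747. Algorithms that build their solutions from triangles cannot pass 1/2, because on bipartite inputs they return a spanning tree (compare [6]).

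For edge weights, Călinescu, Fernandes, Karloff and Zelikovsky [2] proved ratio 1/3 + 1/72, and nothing above the unweighted record was known.

Two related problems are also well studied. For Maximum Planar Triangles, which asks for a plane subgraph with the most triangular faces, Chalermsook, Schmid and Uniyal [7] proved ratio 1/6 and asked whether it can be improved. For Maximum Outerplanar Subgraph, Călinescu, Kaul and Kudarzi [4] proved 7/10.

**New results.** All algorithms below are deterministic and run in polynomial time for fixed ε > 0. The exponents are very large.

**Theorem 1.** *Maximum Planar Subgraph has a 0.532-approximation.*

**Theorem 2.** *Maximum Weight Planar Subgraph has a (1/2 − ε)-approximation.*

**Theorem 3.** *(a) Maximum Planar Triangles has a (1/4 − ε)-approximation. (b) Maximum Outerplanar Subgraph has a (17/24 − ε)-approximation.*

**The method.** Kociumaka and Pilipczuk [11] work with deletable and undeletable vertices. By inserting new undeletable vertices, they turn deletable vertices into *tents*, whose neighbours are all undeletable. Tents interact only through the undeletable part. They can therefore be counted against that part, credited in advance in a measure, and selected through a matroid.

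Our method resembles this scheme and takes the word *tent* from it, although we use none of their theorems. Our tents are connected sets of bounded size, attached to vertices called *pegs*. A counting argument disposes of tents with three or more pegs. A tent with two pegs behaves like an edge between them, so planarity is guaranteed if these edges form a pseudoforest. A linear program selects tents fractionally, and a measure guides the rounding.

Two ideas are borrowed. The basic rounding step is correlated rounding in the style of Kleinberg and Tardos [10]. Attaching many small pieces to one pair of vertices generalizes the spruces of [3].

**Conventions.** Fix a small rational ε > 0, and put λ = ⌈ln(1/ε)⌉ and δ = ελ. Note that δ → 0 as ε → 0. In error terms, O(·) hides absolute constants.

The cyclomatic number cyc(Γ) of a graph Γ is its number of edges, minus its number of vertices, plus its number of components.

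We use two standard facts. Every simple planar graph has an orientation with outdegree at most 3. Gluing two planar graphs along one vertex or one edge preserves planarity. We also use the following theorem.

**Theorem KPR** (Klein, Plotkin, Rao [9]). *There is a constant c with the following property. Given a planar graph with nonnegative edge weights and η ∈ (0,1), one can delete at most an η fraction of the weight so that any two vertices in the same remaining component are joined, in the original graph, by a path of at most c/η edges.*

If the maximum degree is at most Δ, each remaining component has at most $(\Delta+1)^{\lceil c/\eta\rceil}$ vertices.

## 2. Every weighted planar graph almost consists of tents

For a graph H with edge weights w, let W(v) be the total weight of the edges at v, and let $W(C)=\sum_{v\in C}W(v)$.

**Lemma 4.** *There is a computable K = K(ε) with the following property. For every planar graph H with positive edge weights there exist an integer k ≤ K, a set of discarded edges of weight at most εw(H), and a partition of V(H) into connected sets of size at most k, called tents, such that:*

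1. *Each tent C has at most two pegs, which are vertices outside C and adjacent to C.*
2. *Each undiscarded edge is owned by exactly one tent C. It lies inside C or joins C to one of its pegs.*
3. *If u is a peg of C, then W(C) ≤ (ε/k)W(u).*

*Proof.* Let η = ε/25 and ω = w(H), so that $\sum_vW(v)=2\omega$. Define

$$\Delta_0=1,\qquad k_j=(\Delta_j+1)^{\lceil c/\eta\rceil},\qquad \Delta_{j+1}=\lceil k_j^2\Delta_j^{k_j}/\eta\rceil .$$

Each edge e has two ratios W(v)/w(e), one for each end v. For some j < ⌈1/η⌉, the edges having a ratio in $(\Delta_j,\Delta_{j+1}]$ weigh at most 2ηω. Discard them, and write $k=k_j$, $\Delta=\Delta_j$ and $\Delta'=\Delta_{j+1}$. A remaining edge is *heavy* at an end if its ratio there is at most Δ. It is *light* there if the ratio exceeds Δ′.

*Edges light at both ends.* Orient H with outdegree at most 3 and charge each such edge to its tail, as in [8]. These edges weigh at most $3\sum_vW(v)/\Delta'\le6\eta\omega$. Discard them.

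*Edges heavy at both ends.* These form a graph on V(H) of maximum degree at most Δ. By Theorem KPR, we can discard weight at most ηω so that its components have at most k vertices. These components are the tents, and each owns its edges.

*Mixed edges.* Let e = vu be heavy at v and light at u. The tent C containing v owns e, and we declare u a peg of C. Along an edge that is heavy at both ends, W changes by a factor of at most Δ. Hence

$$W(C)\le k\Delta^{k-1}W(v)\le k\Delta^k w(e)<k\Delta^kW(u)/\Delta'\le(\eta/k)W(u).$$

This proves property 3 and shows that u ∉ C.

*Tents with at least three pegs.* For i ∈ ℤ, let $\mathcal C_i$ be the set of such tents with $2^i\le W(C)<2^{i+1}$. Their pegs lie in $U_i=\{u:W(u)\ge2^i/\eta\}$, which is disjoint from all of these tents. Contracting the tents gives a simple bipartite planar graph between $\mathcal C_i$ and $U_i$. Thus $3|\mathcal C_i|\le2(|\mathcal C_i|+|U_i|)$, that is, $|\mathcal C_i|\le2|U_i|$. Consequently

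$$\sum_i\sum_{C\in\mathcal C_i}W(C)\le4\sum_i2^i|U_i|=4\sum_u\ \sum_{i:\,2^i\le\eta W(u)}2^i\le16\eta\omega .$$

Discard the mixed edges owned by these tents, leaving them with no pegs.

The total discarded weight is at most (2+6+1+16)ηω = εω. ∎

The lemma is applied only to an unknown optimal solution, in the analysis. Each algorithm tries every k ≤ K and returns its best result.

## 3. A rounding lemma

Consider a family of *items*. Item i has a set $S_i\subseteq V$, a fee $d_i\ge0$, and rewards $c_i(T)$ for the sets $T\subseteq S_i$ with 1 ≤ |T| ≤ 4. Rewards are nonnegative when |T| ≥ 2. Rewards of singletons may have either sign. All numbers are rational.

A *packing* is a list of *pieces* (i,S), where $S\subseteq S_i$ and the sets S are pairwise disjoint. An item may occur in several pieces. The *value* of the packing is the sum of $\sum_{T\subseteq S}c_i(T)-d_i$ over its pieces.

**Lemma 5.** *Fix a rational z ∈ (0,1). Given x ≥ 0 satisfying*

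$$\sum_{i:\,v\in S_i}x_i\le1\qquad(v\in V),\tag{1}$$

*one can find in deterministic polynomial time a packing of value at least*

$$\sum_ix_i\left(\sum_Tc_i(T)\frac{1-(1-z)^{|T|}}{|T|}-d_i\ln\frac1{1-z}\right).$$

*Proof.* Drop items with empty sets. Add dummy singleton items, without rewards or fees, so that equality holds in (1). Then $\sum_i x_i\le n$.

Choose $\gamma_1,\gamma_2,\ldots\in(0,1/(n+4)]$, all but the last equal to 1/(n+4), with $\prod_j(1-\gamma_j)=1-z$. For fixed z, there are linearly many of them.

In round j, independently draw at most one item, choosing i with probability $\gamma_jx_i$. The drawn item takes all of its vertices that have not yet been taken.

A set T of size s meets the item drawn in round j with probability at most $s\gamma_j$, with equality if s = 1. So the reward $c_i(T)$ is collected with probability at least

$$x_i\sum_j\gamma_j\prod_{l<j}(1-s\gamma_l)=x_i\frac{1-\prod_j(1-s\gamma_j)}s\ge x_i\frac{1-(1-z)^s}s .$$

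For s = 1 the probability is exactly $x_iz$, so negative singleton rewards are accounted for correctly. The expected number of draws of item i is $x_i\sum_j\gamma_j\le x_i\ln\frac1{1-z}$. This proves the bound in expectation.

Given the outcomes of the first rounds, the conditional expected value can be computed exactly. One uses the same sum of products, with the true probability that a round meets T. The method of conditional expectations therefore applies. Finally, remove the dummy pieces. ∎

With z = 1−ε, a nonnegative reward on T is counted with factor at least (1−ε)/|T|, and a fee with factor at most λ.

## 4. The weighted problem: proof of Theorem 2

Delete the edges of weight zero, and let L = ⌈1/ε⌉. An item consists of

- a nonempty set $S_i$ of at most kL vertices;
- optionally, a root $r_i\notin S_i$;
- a planar subgraph $P_i$ of G on $S_i$ and the root.

An edge vv′ of $P_i$ inside $S_i$ gives reward w(vv′) to {v,v′}. An edge $vr_i$ gives reward $w(vr_i)$ to {v}. Write $w_i^{\rm in}$ and $w_i^{\rm root}$ for the total weights of these two kinds of edges. A rootless item has no fee. The fee of a rooted item is the largest weighted degree in $P_i$ of a vertex of $S_i$.

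There are polynomially many items. Subject to (1) and x ≥ 0, maximize

$$\sum_ix_i\Big((1-\varepsilon)\big(w_i^{\rm root}+\tfrac12w_i^{\rm in}\big)-\lambda d_i\Big).$$

Lemma 5 with z = 1−ε gives a packing whose value is at least the optimum of this linear program.

**The optimum is large.** Apply Lemma 4 to an optimal planar subgraph H, of weight ω. A tent without pegs becomes a rootless item. Every other tent chooses as its root the peg to which it owns the most weight. This keeps at least half the weight of its peg edges.

For each root r, sort its tents by decreasing W(C). Group them consecutively into bundles of L tents, the last possibly smaller. Each bundle, with its owned inner edges and its owned edges to r, is an item.

The fee of a bundle is at most its largest W(C). For the first bundle at r, this is at most εW(r). For a later bundle, it is at most the average of W(C) over the preceding bundle. So all fees together are at most 2εω + 2ω/L ≤ 4εω.

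These items have disjoint sets $S_i$. Hence the optimum is at least (1−ε)²ω/2 − 4δω.

**A packing gives a planar subgraph.** Process the nonempty pieces one at a time. Maintain a planar subgraph of G and an auxiliary forest of parent pointers on V, both initially edgeless. Call the parentless vertex of a tree its *top*. We keep two invariants: each component of the subgraph lies within one tree, and only vertices of processed sets have parents.

Consider a piece (i,S) with root r. All vertices of S are tops. If the top of the tree containing r belongs to S, remove it from S. This loses weight at most $d_i$.

The vertices of S ∪ {r} now lie in distinct trees, and hence in distinct components. Adding $P_i[S\cup\{r\}]$ therefore preserves planarity and repeats no edge. Make r the parent of every vertex of S.

For a rootless piece, add $P_i[S]$ and make one vertex of S the parent of the others.

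The resulting planar subgraph weighs at least the value of the packing, which is at least (1/2 − O(δ))ω. Choosing ε small enough proves Theorem 2. ∎

## 5. Beyond one half: proof of Theorem 1

We treat components separately, so assume that G is connected. We solve inputs of bounded size by brute force, so assume that n is large in terms of ε.

We gain over Section 4 in two ways. Some tents keep both pegs, and vertices left unused are connected by bridges at the end.

### 5.1 Items and the linear program

For each u ∈ V create a new vertex û, adjacent to the neighbours of u in V. Call the resulting graph Ĝ. The new vertices serve as the pegs of items, and no two of them are adjacent. An *arc* is an ordered pair (a,b) of distinct pegs, and a is its *tail*. Put

$$L=\lceil k/\varepsilon\rceil,\qquad D=2k+3.$$

An item i now consists of

- an arc $f_i=(a,b)$ and a nonempty set $S_i\subseteq V$ of size at most kL;
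- a subgraph $P_i$ of Ĝ on $S_i\cup\{a,b\}$, such that $P_i+ab$ is planar and every vertex of $S_i$ has degree at most k+1 in $P_i$;
- a set of *marked* triangles, all of which are bounded faces in one plane drawing of $P_i$.

Marked triangles are linearly independent in the cycle space. So a subgraph of $P_i$ containing t of them has cyclomatic number at least t.

For A ⊆ V, define the following counts in $P_i$:

| Symbol | What it counts |
|---|---|
| $e_i(A)$ | edges with both ends in A |
| $h_i(A)$ | edges between A and a peg |
| $t_i(A)$ | marked triangles with three vertices in A |
| $t'_i(A)$ | marked triangles with a peg and two vertices in A |

We omit the argument when A = V. The linear program has variables $x_i\ge0$ for items and $y_f\ge0$ for arcs. It maximizes

$$\sum_ix_i\left(0.338\,e_i+0.317\,h_i+\frac{t_i}{24}+\frac{t_i'}{16}\right)$$

subject to (1) and

$$\sum_{i:\,f_i=f,\ v\in S_i}x_i\le y_f\quad\text{for every arc } f\text{ and every } v\in V,\tag{2}$$

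$$\sum_by_{(a,b)}\le3\quad\text{for every peg }a,\tag{3}$$

$$\sum_ix_i+\sum_fy_f\le40\varepsilon n/k.\tag{4}$$

The program has polynomial size. Let LP denote its optimum.

**Lemma 6.** *Let H be a plane subgraph of G with m edges. For some k ≤ K there are a set Y of arcs with outdegree at most 3, and a family of items with disjoint sets $S_i$ and arcs in Y, such that:*

1. *The number of items plus |Y| is at most 13εm/k + 2.*
2. *Reading û as u, the items are edge-disjoint subgraphs of H, and they contain all but at most 25εm of its edges.*
3. *The marked triangles are exactly the bounded triangular faces of H none of whose edges is omitted.*

*Proof.* Apply Lemma 4 with unit weights, and let U be the set of all pegs of tents. Every vertex of U has degree at least k/ε, so |U| ≤ 2εm/k. A tent owns at most 3k edges, since these form a planar graph on at most k+2 vertices.

Discard the tents that meet U. Define a simple graph Q on U by joining u and u′ if they are the two pegs of a remaining tent. The graph Q is a minor of H, so it is planar. For each edge of Q, discard one tent that witnesses it. In total, at most εm + 3k·4|U| ≤ 25εm edges have been discarded.

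Extend Q to a connected planar graph Q′ on at least two vertices, adding vertices of G only if |U| < 2. Let Y be an orientation of Q′ with outdegree at most 3, transferred to the copies û. Then |Y| ≤ 3|U|+1.

Assign each remaining tent that owns an edge to an edge of Q′ containing all of its pegs. Group the tents assigned to each edge into bundles of L, the last possibly smaller. There are at most m/L + |Y| bundles, which gives property 1.

Each bundle, with its owned edges and with each peg u replaced by û, is an item. The degree bound is immediate. To see that $P_i+ab$ is planar, consider two cases.

- If ab comes from an edge of Q, contracting its discarded witness exhibits $P_i+ab$ as a minor of H.
- Otherwise no component of $P_i$ contains both a and b, so ab is a bridge.

This gives property 2.

Finally, an undiscarded edge never joins two vertices of U, or two different remaining tents. Hence a triangle of undiscarded edges is owned by a single tent. If it is a bounded face of H, it is also a bounded face in the inherited drawing of its item, and we mark it. ∎

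**Lemma 7.** *Let m be the number of edges of a maximum planar subgraph of G. For some k ≤ K,*

$$n/2+\mathrm{LP}\ge0.5322\,m-O(\varepsilon n).$$

*Proof.* A maximum planar subgraph H is connected and spanning. Fix a drawing and apply Lemma 6. Give value 1 to its items and to the arcs of Y, and value 0 to all other variables. This is feasible for large n. Let e, h, t, t′ be the totals over these items. Then e + h ≥ m − O(εn).

Let ρ = 3n−6−m. By Euler's formula, H has 2n−4−ρ faces, and the sum of ℓ−3 over all face lengths ℓ equals ρ. Thus there are at most ρ nontriangular faces, and their lengths sum to at most 4ρ. Only O(εn) triangular faces are unmarked. Therefore

$$t+t'\ge2n-2\rho-O(\varepsilon n).$$

Now count the 2h sides of the peg edges. Exactly 2t′ of them lie on marked triangles, O(εn) lie on unmarked triangles, and at most 4ρ lie on longer faces. Hence

$$t'\ge h-2\rho-O(\varepsilon n).$$

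We have t/24 + t′/16 = (t+t′)/24 + t′/48 and 0.317 + 1/48 > 0.3378. So

$$\frac n2+\mathrm{LP}\ge0.3378\,m+\frac{7n}{12}-\frac\rho8-O(\varepsilon n)\ge0.4628\,m+\frac{5n}{24}-O(\varepsilon n).$$

Finally, n ≥ m/3 and 0.4628 + 5/72 > 0.5322. ∎

Fix an optimal solution (x,y). It remains to construct a planar subgraph of G with at least n/2 + LP − O(δn) edges. Each $P_i$ has at most $3|S_i|$ edges, and no more marked triangles than edges. So (1) gives

$$\sum_ix_i(e_i+h_i+t_i+t_i')\le6n.\tag{5}$$

### 5.2 First phase: collecting edges

Set

$$z=\frac{15}{32},\qquad\kappa=\frac3z=6.4,\qquad N=8n,\qquad R=\sum_ix_i+\frac1z\sum_fy_f .$$

By (4), DR = O(εn).

A *state* consists of a subgraph Γ of Ĝ, a set A ⊆ V of *available* vertices, a set F of *fresh* pegs, and a counter M. Initially Γ is edgeless, A = V, all pegs are fresh, and M = 0. There are four kinds of moves.

- **Single.** Choose an item i and one of its pegs r. Add $P_i[(S_i\cap A)\cup\{r\}]$ to Γ, remove $S_i$ from A, and increase M by one.
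- **Burst.** Choose an arc (a,b) with a ∈ F, and a packing inside A of items with this arc. For every piece (i,S), add $P_i[S\cup\{a,b\}]$ to Γ and remove S from A. Then remove a from F and increase M by one.
- **Retire.** Remove one peg from F.
- **Idle.** Do nothing.

Let $\phi_i=1$ if the tail of $f_i$ is fresh, and $\phi_i=0$ otherwise. Put

$$\sigma_j(s)=(1-s/N)^j,\qquad\tau_j(s)=\frac{1-\sigma_j(s)}s .$$

When j moves remain, we credit future gains by

$$\begin{aligned}\Psi_j=\sigma_j(1)|A|+\sum_ix_i\Big[&\tau_j(2)e_i(A)+\tfrac12\tau_j(1)h_i(A)+\tfrac12\tau_j(1+\kappa)\phi_ih_i(A)\\&+\tfrac13\sigma_j(3)t_i(A)+\tfrac14\sigma_j(2)t'_i(A)\Big].\end{aligned}$$

The *measure* of the state is

$$\mu_j=|E(\Gamma)|-DM+\Psi_j-\frac z{2\kappa}\sum_ix_i\phi_ie_i-\frac{jDR}N .$$

**Lemma 8.** *For every state and every j ≥ 1, one can find in polynomial time a move such that* $\mu_{j-1}(\text{new state})\ge\mu_j(\text{old state})$.

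*Proof.* **Prices.** Expand $\Psi_{j-1}$ in the old state into nonnegative terms, one for each vertex, edge or triangle counted in each summand. Each term depends on certain vertices remaining available. The terms containing $\phi_i$ also depend on one peg remaining fresh.

For v ∈ A, let p(v) be the sum of the terms that depend on v. For a ∈ F, let p(a) be the sum of the terms that depend on the freshness of a. Extend p additively to sets.

In every term, the argument s of σ or τ equals the number of available vertices on which the term depends, plus κ if it depends on a fresh peg. Also,

$$N(\sigma_j(s)-\sigma_{j-1}(s))=-s\sigma_{j-1}(s),\qquad N(\tau_j(s)-\tau_{j-1}(s))=1-s\tau_{j-1}(s).$$

Evaluating both measures in the old state therefore gives

$$N(\mu_j-\mu_{j-1})=\sum_ix_i\Big[e_i(A)+\frac{1+\phi_i}2h_i(A)\Big]-p(A)-\kappa p(F)-DR.\tag{6}$$

**Profits.** For a ∈ F, let $g(a)=\frac z{2\kappa}\sum x_ie_i$, summed over the items whose arc has tail a. Define the *profit* of a move as

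- the number of edges it adds,
- minus D if it increases M,
- minus the prices of the elements it removes from A and F,
- plus g(a) if it removes a from F.

Every term of $\Psi_{j-1}$ that the move destroys is included in at least one of these prices. So the move changes $\mu_{j-1}$ by at least its profit.

It now suffices to list polynomially many moves, with nonnegative rates summing to N, whose rate-weighted total profit is at least (6). The most profitable listed move then proves the lemma.

**Singles.** For each item with $\phi_i=0$, give each of its two single moves rate $x_i/2$. Together they contribute

$$x_i\big[e_i(A)+\tfrac12h_i(A)-p(S_i\cap A)-D\big].$$

**Bursts.** Let f = (a,b) be an arc with a ∈ F and $y_f>0$. Apply Lemma 5, with our z, to the items with arc f. Use the sets $S_i\cap A$, the fractional values $x_i/y_f$, and no fees. Constraint (2) supplies hypothesis (1).

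Give reward 1 to each edge of $P_i$ inside $S_i\cap A$. Give each singleton {v} a reward equal to its number of peg edges in $P_i$, minus p(v).

Give the resulting burst rate $y_f/z$. Since (1−(1−z)²)/2 = z(1−z/2), it contributes at least

$$\sum_{i:\,f_i=f}x_i\Big[\big(1-\tfrac z2\big)e_i(A)+h_i(A)-p(S_i\cap A)\Big]+\frac{y_f}z\big(g(a)-p(a)-D\big).$$

**Other moves.** Retire each a ∈ F at rate $\kappa-\sum_by_{(a,b)}/z$, which is nonnegative by (3). Each fresh peg is now removed at total rate exactly κ. The rates so far sum to at most n + κn ≤ N. Give the remaining rate to the idle move.

**Summing.** By (1), the vertex prices total at most p(A). The peg prices total κp(F), and the charges D total at most DR. The terms g(a) total $\frac z2\sum_ix_i\phi_ie_i$. This covers the loss $\frac z2\sum_ix_i\phi_ie_i(A)$ in the bursts. The total is therefore at least (6). ∎

Choose an integer J with |J − N ln 2| ≤ 1, and apply Lemma 8 for j = J, …, 1.

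For each argument s that we use, $\sigma_J(s)=2^{-s}+O(1/n)$. Up to errors O(1/n), the coefficients of $x_ie_i$ and $x_ih_i$ in the initial measure are, respectively,

$$\frac38-\frac z{2\kappa}=\frac38-\frac{225}{6144}>0.338,\qquad \frac14+\frac{1-2^{-7.4}}{14.8}>\frac14+\frac{127/128}{14.8}>0.317.$$

Likewise, the coefficients of $x_it_i$, $x_it'_i$ and |A| = n are 1/24, 1/16 and 1/2. By (5), the initial measure is at least n/2 + LP − O(εn).

Let Γ₁, A and M₁ describe the final state. Since $\sigma_0=1$ and $\tau_0=0$, we obtain

$$|E(\Gamma_1)|-DM_1+|A|+\sum_ix_i\Big(\frac{t_i(A)}3+\frac{t'_i(A)}4\Big)\ge\frac n2+\mathrm{LP}-O(\varepsilon n).\tag{7}$$

### 5.3 Second phase: collecting triangles

Replace each item i by two rooted versions, one for each of its pegs r. Each version has set $S_i\cap A$, fractional value $x_i/2$ and fee D. Every marked triangle in $P_i[(S_i\cap A)\cup\{r\}]$ gives reward 1 to its set of non-peg vertices.

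Apply Lemma 5 with parameter 1−ε. For each piece (i,S) with root r, add $P_i[S\cup\{r\}]$ to Γ₁. Call the result Γ₂.

Suppose the packing has M₂ pieces, containing Θ marked triangles in total. A triangle without a peg is rewarded in both versions and has |T| = 3. A triangle with a peg is rewarded in one version and has |T| = 2. By Lemma 5, (4) and (5),

$$\Theta-DM_2\ge\sum_ix_i\Big(\frac{t_i(A)}3+\frac{t'_i(A)}4\Big)-O(\delta n).\tag{8}$$

### 5.4 Returning to G

**The graph Γ₂ is planar.** Each peg is the tail of at most one burst. So the arcs of the bursts form a graph with at most one cycle per component, which is planar. Glue each burst piece, together with the edge ab, onto the corresponding edge ab of this graph. Glue every other piece onto its single peg. Different pieces share no vertex of V, so the result is planar. It contains Γ₂.

**Its cyclomatic number is large.** Form an auxiliary graph with one edge ab for each burst, and one edge from each v ∈ V∖A to a peg of its first-phase piece. The ends of every edge of Γ₁ are connected in this auxiliary graph. Thus a spanning forest of Γ₁ has at most n − |A| + M₁ edges.

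Each second-phase piece meets the rest of the graph only at its peg. It therefore adds its own cyclomatic number, which is at least its number of marked triangles. Hence

$$\mathrm{cyc}(\Gamma_2)\ge|E(\Gamma_1)|-n+|A|-M_1+\Theta .$$

**Clean-up.** Remove the isolated pegs. For each remaining peg û, delete the original vertex u and rename û as u. This gives a planar spanning subgraph of G.

At most 2(M₁+M₂) original vertices are deleted, and each has degree at most k+1. So the cyclomatic number drops by at most 2(k+1)(M₁+M₂).

Finally, add edges of G between different components until the subgraph is connected. This preserves planarity and the cyclomatic number.

A connected spanning subgraph has n − 1 + cyc edges. Since D = 2(k+1)+1, inequalities (7) and (8) show that the number of output edges is at least

$$|E(\Gamma_1)|-DM_1+|A|+\Theta-DM_2-1\ \ge\ \frac n2+\mathrm{LP}-O(\delta n).$$

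For the k of Lemma 7, this is at least (0.5322 − O(δ))m, because m ≥ n−1. A sufficiently small absolute constant ε gives ratio 0.532. This proves Theorem 1. ∎

## 6. Proof of Theorem 3

**(a)** Let H be an optimal plane subgraph, with t triangular faces. We may assume that every edge of H lies on a triangular face, so H has m ≤ 3t edges. We also try all plane subgraphs of bounded size, so we may assume that t is large in terms of ε.

Use the items of Section 5. Subject only to (1) and x ≥ 0, maximize

$$\sum_ix_i\big((1-\varepsilon)(t_i/3+t'_i/4)-\lambda D\big).$$

By Lemma 6, the optimum is at least t/4 − O(δt). Run the second phase with A = V. By Lemma 5, Θ − DM₂ is at least this optimum.

Draw each piece with its peg on the outer face. Changing the outer face loses at most one marked face. Draw pieces with a common peg side by side around it.

The clean-up deletes at most one vertex per piece, and each deletion destroys at most k+1 marked faces. Since k+2 ≤ D, at least Θ − DM₂ ≥ (1/4 − O(δ))t triangular faces remain.

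**(b)** Assume that G is connected and large. Let H be an optimal outerplane subgraph, which is connected and spanning. Suppose it has m edges, t triangular inner faces and q quadrilateral inner faces. We compute two solutions and return the larger.

*First solution.* A triangular cactus is a graph in which every edge lies on a cycle and every cycle is a triangle. An outerplane graph with t inner triangles contains a triangular cactus with at least t/2 triangles [4]. A triangular cactus of G with the most triangles can be found in polynomial time by graphic matroid parity [1]. Adding bridges gives an outerplanar subgraph with at least n − 1 + t/2 edges.

*Second solution.* Apply the proof of Lemma 6 to H. Since H has no $K_{2,3}$ minor, each edge of Q has at most two witnessing tents. Discard all of them, which costs O(εn) further edges.

Every remaining tent now has at most one peg. So every cycle of undiscarded edges is owned by one tent, and no component of an item contains both of its pegs.

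Accordingly, allow only outerplanar items in which no component contains both pegs. Mark inner faces of length 3 or 4 in an outerplane drawing of the item. Each marked cycle adds reward 1 to its set of non-peg vertices, and every fee is D.

Subject to (1), maximize the linear function whose coefficient for an item with t° marked triangles and q° marked quadrilaterals is (1−ε)(t°/3 + q°/4) − λD. The items obtained from H show that the optimum is at least t/3 + q/4 − O(δn). Lemma 5 with z = 1−ε gives a packing of at least this value.

Keep both pegs of each piece. Each component of a piece meets the rest in at most one vertex. So the union is outerplanar, and its cyclomatic number is at least the number of marked cycles it contains. The fees pay for the clean-up, as in Section 5.4. After adding bridges we have at least n − 1 + t/3 + q/4 − O(δn) edges.

*Comparison.* The larger solution has at least the average of the two bounds, namely n − 1 + 5t/12 + q/8 − O(δn) edges. If H has b blocks, then summing over the lengths ℓ of its inner faces gives

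$$n-1=b+\sum(\ell-2),\qquad m=b+\sum(\ell-1).$$

We compare contributions term by term. A triangle contributes in the ratio (1+5/12)/2 = 17/24, and a quadrilateral in the ratio (2+1/8)/3 = 17/24. Longer faces and blocks contribute in a ratio of at least 3/4. The output therefore has at least (17/24 − O(δ))m edges. ∎
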